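\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{concl}[theorem]{Conclusion}
\newtheorem{qst}[theorem]{Question}
\newtheorem*{theorem-x}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{disc}[theorem]{Discussion}

\newcommand{\xc}{\mathbf{c}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\de}{\mathcal{D}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\ba}{\mathfrak{B}}
\newcommand{\ca}{\mathbb{C}}
\newcommand{\mon}{\mathfrak{C}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\tlf}{\trianglelefteq}
\newcommand{\rstr}{\upharpoonright}
\newcommand{\vp}{\varphi}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\id}{\operatorname{id}}
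\newcommand{\trg}{T_{\mathbf{rg}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\F}{\mathbb{F}}

\title{A separation theorem for regular ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Malliaris and Shelah used shearing to separate the saturation of two theories in generalized Ehrenfeucht-Mostowski models. We show that the separation can be made by a regular ultrafilter. In ZFC, for every countable context $\xc$ and every regular uncountable $\kappa$, one regular ultrafilter on $\kappa$ is good for all countable low $\xc$-superstable theories, and for no theory in which a single formula is $\xc$-unsuperstable. Neither lowness nor the restriction to a single formula can be removed. Thus shearing gives separations in Keisler's order, and not only in the interpretability order. As an application, the theories of infinite symplectic spaces over the different fields $\F_p$ are pairwise incomparable in Keisler's order, and pseudofinite fields and ACFA in positive characteristic lie strictly above the random graph.
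\end{abstract}

\maketitle

\section{Introduction and motivation}

The purpose of this paper is to show that ultrafilters can see shearing.

Shearing was introduced by Malliaris and Shelah \cite{MS1149} as a weakening of dividing, in which the indiscernible sequence is indexed by a structure from a Ramsey class. The choice of index structure is a \emph{context} $\xc$, and each countable context has its own notion of superstability. Their Separation Theorem \cite[Theorem 7.1]{MS1149} says that if $T_0$ is $\xc$-superstable and $T_1$ is not, then any theory interpreting both has models in which $T_0$ is as saturated as one likes while $T_1$ is not $\aleph_1$-saturated. The sequel \cite{MS1221} computes shearing in random graphs and hypergraphs, and defines the local notion of a \emph{$\xc$-stable} theory.

The motivation for that work was Keisler's order $\tlf$. But regular ultrapowers are $\aleph_1$-saturated, so the models of \cite{MS1149} are not of this kind, and they give separations only in the interpretability order $\tlf^*_1$. Ulrich \cite{Upseudo} proved a transfer from $\tlf^*_1$ to $\tlf^*_{\aleph_1}$, which requires an unsupersimple theory and also does not reach ultrapowers. Our main result is the following; see \ref{main} and \ref{main-c}.

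\begin{theorem-x}
Let $\xc$ be a countable context and $\kappa$ a regular uncountable cardinal. There is a regular ultrafilter $\de$ on $\kappa$ such that, for every countable complete $T$ and every $M\models T$:
\begin{enumerate}
\item[(a)] if $T$ is low and $\xc$-superstable, then $M^\kappa/\de$ is $\kappa^+$-saturated;
\item[(b)] if $T$ is not $\xc$-stable, then $M^\kappa/\de$ is not $\kappa^+$-saturated.
\end{enumerate}
\end{theorem-x}

The hypotheses differ from those of \cite{MS1149} in two places, and both changes are forced. Part (a) is false without ``low'', and part (b) is false with ``not $\xc$-superstable'' (Discussion \ref{sharp}). The gap between the two degrees of saturation can also be kept. For the random graph and for symplectic spaces in (a), we get $\lambda^+$-saturated against not $\aleph_2$-saturated, in ultrapowers, for every uncountable $\lambda$. The bound $\aleph_2$ is best possible. For a general low theory we get an arbitrary gap in $\kappa$-saturated models (Theorem \ref{gap}), but we do not know whether those can be ultrapowers.

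Much is known about Keisler's order on the low theories. Failures of higher amalgamation give infinitely many classes \cite{MS1050}, \cite{Uamal}, and there are continuum many pairwise incomparable classes \cite{MS1167}; see also \cite{MS1218}. However, each incomparable pair known to us involves a theory which was built for the purpose and is not $\aleph_0$-categorical. The theorem above applies to classical examples. Write $\Sp_p$ for the theory of infinite vector spaces over $\F_p$ with a nondegenerate alternating form. In \S\ref{s:cons} we prove that the $\Sp_p$, for $p$ prime, are pairwise incomparable. We also prove that in positive characteristic no completion of ACFA, or of the theory of pseudofinite fields, is equivalent to the random graph. To our knowledge these results are new.

Several ideas are borrowed. We pass to a Boolean algebra by separation of variables \cite{MS999}, and build the algebra and the ultrafilter together as in \cite{MS1167}. Forcing with nonforking formulas goes back to Shelah \cite{Sh93}, and its use for low theories to Ulrich \cite{Ulow}, \cite{Uamal}. The lifting arguments of \S\ref{s:build} are modelled on Suslin forcing \cite{JS} and on matrix iterations \cite{BS}. What is new is the way a type is kept omitted. We do not use a chain condition of the algebra for this. We preserve a Ramsey-theoretic property of the \emph{elements of the ultrafilter}, called largeness, under which the parameters of the type behave like a Luzin set.

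Sections \ref{s:def}--\ref{s:shapes} contain the model theory, and \S\S\ref{s:fans}--\ref{s:sep} the construction. Some questions are collected in \S\ref{s:q}.

\section{Basic notation and definitions}\label{s:def}

\begin{conv}
Theories are complete and, unless named $T_*$, countable. The monster model is $\mon$. Parameters $a,b,c,d$ may be finite tuples, while $x$ is a single variable. A regular ultrafilter $\de$ on $\lambda$ is \emph{good for} $T$ if $M^\lambda/\de$ is $\lambda^+$-saturated for $M\models T$. For $\kappa\le\lambda$, the $\kappa^+$-saturation of $M^\lambda/\de$ depends only on $T$ \cite{Ke}. We write $T\tlf_\lambda T'$ if every regular ultrafilter on $\lambda$ which is good for $T'$ is good for $T$, and $T\tlf T'$ if this holds for all $\lambda$.
\end{conv}

We recall the definitions of \cite[5.2, 6.2]{MS1149} and \cite[\S1]{MS1221}. Let $\xc=(I,\mk)$ be a countable context and let $J\supseteq I$ be an $\aleph_0$-saturated member of $\mk$. Let $I'\subseteq I''\subseteq I$ be finite and let $\bar t$ enumerate $I''$. The formula $\vp(\bar x,c)$ \emph{shears over $A$ for} $(I',I'')$ if there is a family $(b_{\bar s})$, indexed by the realizations in $J$ of the quantifier-free type of $\bar t$ over $I'$, such that:
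\begin{itemize}
\item $b_{\bar t}=c$, and the set of all $\vp(\bar x,b_{\bar s})$ is inconsistent;
\item the type over $A$ of a finite subfamily depends only on the quantifier-free type of its indices over $I'$.
\end{itemize}
The theory $T$ is \emph{$\xc$-unsuperstable} if there are increasing finite sets $I'_n$ with union $I$, increasing sets $B_n$, and a consistent set $\{\vp_n(\bar x,e_n):n<\omega\}$ with $e_n$ from $B_{n+1}$, such that $\vp_n(\bar x,e_n)$ shears over $B_n$ for $(I'_n,I'_{n+1})$. Otherwise it is \emph{$\xc$-superstable}. It is \emph{$\xc$-stable} if there is no such witness in which all the $\vp_n$ are the same formula.

We isolate the features of a context that will be used.

\begin{defn}[Frames]\label{frame}
Let $J$ be a structure and let $I_0\subseteq I_1\subseteq\cdots$ be finite subsets of $J$ with union $I$. A \emph{partial isomorphism} is a map preserving quantifier-free formulas. Let $E$ be the set of partial isomorphisms $g:I\to J$.

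Write $g\sim_n g'$ if $g$ and $g'$ agree on $I_n$. For finite sequences from $E$, write $\bar g\cong\bar g'$ if $g_l(s)\mapsto g'_l(s)$, for all $l$ and all $s\in I$, is a partial isomorphism. An \emph{array} is a function $a$ from $E$ to the tuples of $\mon$ of a fixed length, which is constant on $\sim_n$-classes for some $n$. We then say $a$ is \emph{supported on} $I_n$. A set of arrays is \emph{indiscernible} if, for $a_0,\dots,a_r$ in it, the type of $(a_l(g_l))_{l\le r}$ depends only on the $\cong$-class of $\bar g$.

We call $(J,\langle I_n\rangle)$ a \emph{frame} if the following hold.
\begin{enumerate}
\item[(H)] A finite partial isomorphism of $J$ can be extended so that its domain contains any given countable set.
\item[(M)] For any family of arrays $(a_i)$, in any theory, there is an indiscernible family $(a'_i)$ with the same supports which is \emph{based on} it. This means that every formula true of $(a'_{i_l}(g_l))_l$ is true of $(a_{i_l}(g'_l))_l$ for some $\bar g'\cong\bar g$.
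\end{enumerate}
\end{defn}

\begin{obs}
A countable context, with any choice of $\langle I_n\rangle$, gives a frame.
\end{obs}

\begin{proof}
(H) is the homogeneity of $J$. For (M), form a structure consisting of a model containing all values of the arrays, a copy of $J$, and, for each $a_i$ supported on $I_n$, a function sending the enumeration of $g[I_n]$ to $a_i(g)$. Apply the Ramsey property \cite[2.9]{MS1149} to the copy of $J$, and evaluate these functions on the skeleton of the resulting model. The reflection clause gives what is required with finite partial isomorphisms in place of $\cong$, and (H) extends them.
\end{proof}

\begin{defn}\label{WS}
Fix a frame. We consider two properties of a theory $T$.
\begin{enumerate}
\item[(W)] Whenever $\{a_i:i<\omega\}$ is an indiscernible set of arrays and $\{\theta(x,a_i(\id)):i<\omega\}$ is consistent, there is $m$ such that $\{\theta(x,a_i(g)):i<\omega,\ g\sim_m\id\}$ is consistent.
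\item[(S)] There are a formula $\vp(\bar x,y)$, arrays $c_n$, and finite sequences $\bar g^n$ of elements $\sim_n\id$, for $n<\omega$, such that:
\begin{itemize}
\item $\{\vp(\bar x,c_n(g)):n<\omega\}$ is consistent for every $g\in E$;
\item $\bigwedge_l\vp(\bar x,c_n(g_l))$ is inconsistent whenever $\bar g\cong\bar g^n$.
\end{itemize}
\end{enumerate}
\end{defn}

Property (W) is a form of the weak definability of \cite[\S4]{MS1149}.

\begin{claim}\label{translate}
In a frame given by a countable context $\xc$, every $\xc$-superstable theory has \textup{(W)}, and every theory which is not $\xc$-stable has \textup{(S)}.
\end{claim}

\begin{proof}
Suppose (W) fails for $\theta$ and $(a_i)$. Choose $m_0$ with $I_{m_0}$ nonempty and supporting $a_0$. Given $m_r$, choose a finite $u$ such that $\{\theta(x,a_i(g)):i\in u,\ g\sim_{m_r}\id\}$ is inconsistent. Then choose $m_{r+1}>m_r$ so that the $a_i$ with $i\in u$ are supported on $I_{m_{r+1}}$. Let $B_r$ consist of the entries of $a_i(\id)$ for those $a_i$ supported on $I_{m_r}$. The formula $\bigwedge_{i\in u}\theta(x,a_i(\id))$ is over $B_{r+1}$, and it shears over $B_r$ for $(I_{m_r},I_{m_{r+1}})$. So $T$ is $\xc$-unsuperstable.

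Now let $\vp$, $I'_n$, $e_n$ witness that $T$ is not $\xc$-stable. Write the $n$th shearing family as $b_n(g)$, for $g\in E$ fixing $I'_n$ pointwise. We define arrays $c_n$, depending only on $g\rstr I'_{n+1}$, with $(c_i(g))_{i\le n}\equiv(e_i)_{i\le n}$ for all $g$. Let $K$ be a maximal set of members of $E$ agreeing on $I'_n$. The tuple $c_{<n}(g)$ is constant on $K$. By (H), each finite $\bar g$ from $K$ is isomorphic to some $\bar g'$ whose members fix $I'_n$. By compactness we may define $c_n$ on $K$ so that always
\[ \big(c_{<n}(g_0),(c_n(g_l))_l\big)\equiv\big(e_{<n},(b_n(g'_l))_l\big). \]
Let $\bar g^n$ witness the inconsistency of the $n$th family. Passing to a subsequence whose $n$th term has $I'\supseteq I_n$ gives (S).
\end{proof}

\section{Nonforking in low theories}\label{s:low}

In this section $T$ is \emph{low} \cite{Bu}. That is, $T$ is simple, and for each $\theta(\bar x,y)$ there is $k$ such that along any indiscernible sequence $\theta$ is either consistent or $k$-inconsistent.

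We use the basic theory of forking in simple theories \cite{Kim}, including Kim's lemma and the independence theorem over models. We also use the following standard consequence. If $(b_i)$ is $D$-indiscernible and $\theta(x,b_0)$ does not fork over $D$, then neither does $\theta(x,b_0)\wedge\theta(x,b_1)$.

Say that $\chi(y,z)$ \emph{certifies} $\theta(x,y)$ if $\models\chi(a,d)$ implies that $\theta(x,a)$ does not fork over $d$. The next observation is well known.

\begin{obs}\label{open}
If $\theta(x,a)$ does not fork over $D$, then it does not fork over some finite tuple $d$ from $D$. For any such $d$, some formula true of $(a,d)$ certifies $\theta$.
\end{obs}

\begin{proof}
Let $k$ be given by lowness. For $z$ of any length, ``$\theta(x,y)$ divides over $z$'' is the partial type saying that $y$ begins a $z$-indiscernible sequence along which $\theta$ is $k$-inconsistent. Apply compactness.
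\end{proof}

For countable $D$, whether $\theta(x,a)$ divides over $D$ is an arithmetical property of $\tp(aD)$. So dividing, lowness and certification are absolute to forcing extensions.

A \emph{tree of height $k$} is a nonempty $Z\subseteq\omega^{\le k}$, closed under initial segments, in which each node of length $<k$ has infinitely many immediate successors. Its set of leaves is $[Z]$. Subtrees are always trees of the same height.

\begin{claim}\label{tree}
Suppose $\chi$ certifies $\theta$, $Z$ is a tree, and $\models\chi(a_\nu,d)$ for $\nu\in[Z]$. Then for some subtree $Z'$, the set $\{\theta(x,a_\nu):\nu\in[Z']\}$ does not fork over $d$.
\end{claim}

\begin{proof}
Let $M$ be a model containing $d$ and all the $a_\nu$. For a leaf $\nu$ put $r_\nu=\tp(a_\nu/\mon)$. For any other node $\sigma$, let $r_\sigma$ be the limit of the types $r_{\sigma^\frown n}$ along a nonprincipal ultrafilter on the successors of $\sigma$. These global types are finitely satisfiable in $M$ and contain $\chi(y,d)$.

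We choose nodes $\sigma_l$ and tuples $b_l\models r_{\sigma_l}\rstr Mb_{<l}$ so that $\Theta_l=\bigwedge_{i\le l}\theta(x,b_i)$ does not fork over $d$. Start with the root. It suffices to show that, for any $i\le l$ with $\sigma_i$ not a leaf, we may take $\sigma_{l+1}$ to be a new successor of $\sigma_i$. Then bookkeeping produces $Z'$, since $b_l=a_{\sigma_l}$ when $\sigma_l$ is a leaf.

Let $c\models\Theta_l$ be independent from $Mb_{\le l}$ over $d$, and let $b\models r_{\sigma_i}\rstr Mb_{\le l}$. Then $b\equiv_M b_i$, and $b$ is independent from $b_{\le l}$ over $M$. Choose $c'$ with $c'b\equiv_M cb_i$. The independence theorem, applied to $\tp(c/Mb_{\le l})$ and $\tp(c'/Mb)$, shows with transitivity that $\Theta_l\wedge\theta(x,b)$ does not fork over $d$. By \ref{open} this is guaranteed by one formula in $r_{\sigma_i}$. That formula belongs to $r_{\sigma_i{}^\frown n}$ for infinitely many $n$.
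\end{proof}

For $D\subseteq X\subseteq\mon$ with $D$ countable, let $Q(X,D)$ be the set of formulas $\psi(x)$ over $X$ which do not fork over $D$, ordered by implication. Two conditions are compatible just when their conjunction is a condition. A generic filter is a complete type over $X$.

\begin{claim}\label{poset}
\textup{(a)} $Q(X,D)$ is ccc.

\textup{(b)} Let $W\subseteq W'$ be transitive models of set theory. Suppose that, in $W$, $D$ is countable and every finitary type over a countable subset of $X$ is realized in $X$. Suppose that $X\subseteq X'$ in $W'$. Then each maximal antichain of $Q(X,D)$ lying in $W$ is predense in $Q(X',D)$.
\end{claim}

\begin{proof}
(a) Consider uncountably many conditions, which we may assume are instances $\theta(x,a_i)$ of one formula. The space of types over $D$ is second countable. So for some distinct $i_n$, the types $\tp(a_{i_n}/D)$ converge to the type of one of the $a_i$. Extract a $D$-indiscernible sequence $(b_n)$ from $(a_{i_n})$. Then $\theta(x,b_0)$ does not fork over $D$, so neither does $\theta(x,b_0)\wedge\theta(x,b_1)$. By \ref{open}, two of the original conditions are compatible.

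(b) In $W$ the antichain $\mathcal A$ is countable, so it lies over a countable $D'\supseteq D$. Since $X$ realizes all types over $D'$, the following holds in $W$: for every $\theta(x,y)$ and every complete type $r(y)$ over $D'$, if $a\models r$ and $\theta(x,a)$ does not fork over $D$, then $\theta(x,a)\wedge\psi$ does not fork over $D$ for some $\psi\in\mathcal A$. This is a $\Pi^1_1$ statement, so it holds in $W'$.
\end{proof}

\section{Shapes}\label{s:shapes}

From now on a frame is fixed. This section contains the one place where (W) is used.

\begin{defn}
A \emph{shape} of height $k$ is a pair $(Z,m)$, where $Z$ is a tree of height $k$ and $m:Z\to\omega$ is weakly increasing along branches. For $i\le k$, define an equivalence relation on $[Z]\times E$ by
\[ (\nu,g)\approx_i(\nu',g')\iff \nu\rstr i=\nu'\rstr i\ \text{ and }\ g\sim_{m(\nu\rstr i)}g'. \]
These become finer as $i$ increases. A shape $(Z',m')$ \emph{refines} $(Z,m)$ if $Z'$ is a subtree of $Z$ and $m'\ge m$ on $Z'$. Its relations $\approx'_i$ then refine the $\approx_i$.

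A \emph{copy} of a finite set $\{(\nu_l,g_l):l<r\}$ is a set $\{(\nu_l,g'_l):l<r\}$ with $\bar g'\cong\bar g$. The natural bijection preserves every $\approx_i$.

Let $j\le k$. A \emph{local system} assigns to each finite $F\subseteq[Z]\times E$ tuples $a^F(\eta)$, $d^F(\eta)$ for $\eta\in F$, of fixed lengths, so that $a^F$ is constant on $\approx_k$-classes and $d^F$ is constant on $\approx_j$-classes.
\end{defn}

\begin{obs}\label{limit}
Given a local system, there is an indiscernible set of arrays $a_\nu$ \textup{(}$\nu\in[Z]$\textup{)} and $d_\sigma$ \textup{(}$\sigma\in Z$ of length $j$\textup{)}, supported on $I_{m(\nu)}$ and $I_{m(\sigma)}$ respectively, with the following property. If $F_0$ is finite and a formula holds of $(a_\nu(g),d_{\nu\rstr j}(g))_{(\nu,g)\in F_0}$, then it holds of $(a^F(\eta),d^F(\eta))_{\eta\in F_1}$ for some copy $F_1$ of $F_0$ and some $F\supseteq F_1$.
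\end{obs}

\begin{proof}
Take the limit type of the assignments along an ultrafilter on the finite sets $F$ which contains $\{F:\eta\in F\}$ for each $\eta$. A realization gives arrays with the stated supports. Now apply (M).
\end{proof}

\begin{lemma}\label{key}
Let $T$ be low with \textup{(W)}, and let $\chi$ certify $\theta$. Suppose a local system satisfies $\chi(a^F(\eta),d^F(\eta))$ for all $F$ and $\eta$. Then there is a refinement $(Z',m')$ of $(Z,m)$ with the following property. Every finite $F_0\subseteq[Z']\times E$ has a copy $F_1$, contained in some $F$, such that for each $\approx'_j$-class $K$ of $F_1$,
\[ \bigwedge_{\eta\in K}\theta(x,a^F(\eta))\ \text{ does not fork over the common value of $d^F$ on $K$.} \]
\end{lemma}

\begin{proof}
Take the arrays of \ref{limit}. They satisfy $\chi(a_\nu(g),d_{\nu\rstr j}(g))$. Fix $\sigma\in Z$ of length $j$. Apply \ref{tree} above $\sigma$ to get a subtree, with set of leaves $L_\sigma$, such that $\{\theta(x,a_\nu(\id)):\nu\in L_\sigma\}$ does not fork over $d_\sigma(\id)$. By indiscernibility, the same holds with any $g$ in place of $\id$. We claim that for some $m_\sigma\ge m(\sigma)$,
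\begin{equation}\label{e:nf}
\{\theta(x,a_\nu(g)):\nu\in L_\sigma,\ g\sim_{m_\sigma}\id\}\ \text{ does not fork over } d_\sigma(\id).
\end{equation}

For each $\sim_{m(\sigma)}$-class $C$, let $d_C$ be the value of $d_\sigma$ on $C$, and let $\mathbf a_C=(a_\nu(g):\nu\in L_\sigma,\ g\in C)$. Choose a Morley sequence $(\mathbf a^l_C)_{l<\omega}$ in $\tp(\mathbf a_C/d_C)$. This defines arrays $a^l_\nu$, with the same supports as the $a_\nu$, such that:
\begin{enumerate}
\item[(i)] for all $C$ and $l$, $(d_C,\mathbf a^l_C)$ has the type of the original $(d_C,\mathbf a_C)$;
\item[(ii)] for all $C$, $(\mathbf a^l_C)_{l<\omega}$ is indiscernible and independent over $d_C$;
\item[(iii)] for all $g$, $\{\theta(x,a^l_\nu(g)):l<\omega,\ \nu\in L_\sigma\}$ is consistent.
\end{enumerate}
Each of these is expressed by formulas required to hold at a finite sequence $\bar g$ and at all sequences isomorphic to it. For (i), this is the indiscernibility of the original arrays. For independence in (ii), the formulas are the negations of those formulas over $d_C\mathbf a^l_C$ which divide over $d_C$, and (i) determines which these are. Hence (i)--(iii) survive when we use (M) to replace the arrays $d_\sigma$, $a^l_\nu$ by an indiscernible family based on them.

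Make this replacement. By (iii) and (W), there is $m_\sigma\ge m(\sigma)$ such that
\[ \{\theta(x,a^l_\nu(g)):l<\omega,\ \nu\in L_\sigma,\ g\sim_{m_\sigma}\id\} \]
is consistent. By (ii) and Kim's lemma, the part with $l=0$ does not fork over $d_\sigma(\id)$. By (i), this gives \eqref{e:nf} for the original arrays.

By (H) and indiscernibility, \eqref{e:nf} holds with any $g_0\in E$ in place of $\id$. Let $Z'$ be the tree with leaves $\bigcup_\sigma L_\sigma$. Put $m'(\nu)=\max(m(\nu),m_\sigma)$ if $\nu$ extends a node $\sigma$ of length $j$, and $m'(\nu)=m(\nu)$ for shorter $\nu$. Given $F_0$, the required nonforking now holds for the arrays on each $\approx'_j$-class of $F_0$. By \ref{open} it is guaranteed by one formula, and \ref{limit} transfers that formula to a copy of $F_0$.
\end{proof}

\section{Fans and large elements}\label{s:fans}

Fix cardinals $\lambda\ge\kappa$ with $\kappa$ regular and uncountable. Let $\delta$ be the ordinal product $2^{\aleph_0}\cdot\kappa$, which has cofinality $\kappa$.

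Up to renaming symbols, at most $2^{\aleph_0}$ theories have (S). We may assume that some theory does, since otherwise a good ultrafilter satisfies \ref{main}. List these theories as $\langle T^\alpha:\alpha<\delta\rangle$, each occurring cofinally often. For each theory fix a countable model and witnesses to (S). Write $M^\alpha$, $\vp^\alpha$, $c^\alpha_n$, $\bar g^{\alpha,n}$ for those of $T^\alpha$.

Let $\ba_0$ be the complete Boolean algebra which adds, with finite conditions, a generic parameter $\dot c_\alpha$ from $M^\alpha$ for $\vp^\alpha$, for each $\alpha<\delta$. Let $\ba_0^\alpha$ be the complete subalgebra generated by the $\dot c_\beta$ with $\beta<\alpha$. If $u\subseteq\delta$ is finite and nonempty and $T^\alpha$ is constant on $u$, put
\[ \mathbf b_u=\Big\|\,\exists\bar x\bigwedge_{\alpha\in u}\vp^\alpha(\bar x,\dot c_\alpha)\,\Big\|. \]

A \emph{filtered algebra} is a ccc complete Boolean algebra $\ba$, having $\ba_0$ as a complete subalgebra, together with an increasing chain of complete subalgebras $\ba^\alpha\supseteq\ba_0^\alpha$ ($\alpha<\delta$) whose union is $\ba$. We put $\ba^\delta=\ba$. Note that in a ccc algebra, the union of a chain of complete subalgebras of uncountable cofinality is again a complete subalgebra.

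\begin{defn}[Fans]\label{fan}
Let $\ba$ be filtered, let $\bar\alpha=(\alpha_0<\dots<\alpha_{k-1})$ be from $\delta$, and put $\alpha_k=\delta$. Let $(Z,m)$ be a shape of height $k$ and let $F\subseteq[Z]\times E$ be finite. A \emph{fan on $F$} consists of a nontrivial complete Boolean algebra $\ca$ and complete homomorphisms $h_\eta:\ba\to\ca$, for $\eta\in F$, such that:
\begin{enumerate}
\item[(F1)] if $\eta\approx_i\eta'$, then $h_\eta$ and $h_{\eta'}$ agree on $\ba^{\alpha_i}$;
\item[(F2)] for each $\eta$ and $i<k$ there is a \emph{label} $\ell_i(\eta)$ from $M^{\alpha_i}$ with $h_\eta\|\dot c_{\alpha_i}=\ell_i(\eta)\|=1$;
\item[(F3)] if $i<k$, $\bar g\cong\bar g^{\alpha_i,\nu(i)}$, and all $(\nu,g_l)$ lie in $F$, then $\bigwedge_l\vp^{\alpha_i}(\bar x,\ell_i(\nu,g_l))$ is inconsistent.
\end{enumerate}
The fan \emph{lies in} $\mathbf b\in\ba$ if $h_\eta(\mathbf b)=1$ for all $\eta$.

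The element $\mathbf b$ is \emph{large at} $\bar\alpha$ if, for some shape $(Z,m)$, every finite $F\subseteq[Z]\times E$ carries a fan lying in $\mathbf b$. It is \emph{large} if it is large at every $\bar\alpha$.
\end{defn}

Informally, a fan is a finite tree of generic filters which branch at the coordinates $\alpha_i$. A fan in $\mathbf b$ remains one if we restrict it to a subset of $F$, transport it to a copy of $F$, refine the shape, or relativize $\ca$ to a nonzero element. We use these operations freely.

\begin{claim}\label{ideal}
\textup{(a)} If $\mathbf b$ is large at $\bar\alpha$, then it is large at each subsequence of $\bar\alpha$.

\textup{(b)} Every filter of large elements extends to an ultrafilter of large elements.
\end{claim}

\begin{proof}
(a) To delete $\alpha_i$, keep just one successor of each node of length $i$, and identify the node with that successor, using the successor's value of $m$. The new relations $\approx_l$ are the old $\approx_l$ for $l<i$ and the old $\approx_{l+1}$ for $l\ge i$. So the same fans work.

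(b) Large elements are nonzero and closed upwards. It suffices to show that the other elements form an ideal. By (a), it is enough to show that if $\mathbf b\vee\mathbf b'$ is large at $\bar\alpha$, then one of $\mathbf b$, $\mathbf b'$ is.

Choose a witnessing shape and a fan on each $F$. After relativizing, each $h_\eta(\mathbf b)$ is $0$ or $1$. These values form a local system in a structure with two named elements, with $d^F$ empty. The arrays given by \ref{limit} are constant, by indiscernibility, so they define a colouring of $[Z]$ with two colours. By induction on the height, some subtree $Z'$ has all its leaves of one colour. By \ref{limit}, every finite subset of $[Z']\times E$ has a copy on which one of our fans takes only this value. So $\mathbf b$ or $\mathbf b'$ is large at $\bar\alpha$, according to the colour.
\end{proof}

\begin{claim}\label{start}
In $\ba_0$, any finite meet of elements $\mathbf b_u$ is large.
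\end{claim}

\begin{proof}
By \ref{ideal}(a) we may assume that $\bar\alpha$ contains all the sets $u$ involved. Let $Z=\omega^{\le k}$. Let $m(\nu)$ be least such that, for each $i$ below the length of $\nu$, the array $c^{\alpha_i}_{\nu(i)}$ is supported on $I_{m(\nu)}$.

Given $F$, consider the tuples $\ell_i(\nu,g)=c^{\alpha_i}_{\nu(i)}(g)$. The tuple $\ell_i$ is constant on $\approx_{i+1}$-classes. By (S), condition (F3) holds, and $\bigwedge_{\alpha_i\in u}\vp^{\alpha_i}(\bar x,\ell_i(\eta))$ is consistent for each $\eta$ and each of the sets $u$. These are finitely many first-order requirements, so we can find labels satisfying them in the countable models $M^{\alpha_i}$. Let $\ca$ be the algebra adding the $\dot c_\beta$ for $\beta$ outside $\bar\alpha$. Let $h_\eta$ set each $\dot c_{\alpha_i}$ equal to $\ell_i(\eta)$ and leave the other coordinates alone.
\end{proof}

\begin{claim}\label{omit}
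Let $\ba$ be filtered, and let $S\subseteq\delta$ be a cofinal set on which $T^\alpha$ is constant. There are no large elements $\mathbf y_\alpha$ \textup{(}$\alpha\in S$\textup{)} such that $\bigwedge_{\alpha\in u}\mathbf y_\alpha\le\mathbf b_u$ for all finite nonempty $u\subseteq S$.
\end{claim}

\begin{proof}
Suppose there are, and write $M$, $\vp$ for the common model and formula. For each parameter $c$ from $M$, let
\[ \mathbf s_c=\bigvee_{\alpha\in S}\big(\mathbf y_\alpha\wedge\|\dot c_\alpha=c\|\big). \]
If $\bigwedge_{l<r}\vp(\bar x,c_l)$ is inconsistent then $\bigwedge_{l<r}\mathbf s_{c_l}=0$, by the assumption on the $\mathbf y_\alpha$. As $M$ is countable, there is $\alpha\in S$ such that all the $\mathbf s_c$ lie in $\ba^\alpha$.

Let $(Z,m)$ witness that $\mathbf y_\alpha$ is large at $(\alpha)$, and pick a leaf $\nu=(n)$ with $n\ge m(\emptyset)$. Take a fan in $\mathbf y_\alpha$ on the set of points $\eta_l=(\nu,g^{\alpha,n}_l)$. These points are all $\approx_0$-equivalent, so the $h_{\eta_l}$ have a common restriction $h$ to $\ba^\alpha$. By (F2), $h(\mathbf s_{\ell_0(\eta_l)})=1$ for every $l$. By (F3), the meet of the $\mathbf s_{\ell_0(\eta_l)}$ is $0$. This is a contradiction.
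\end{proof}

\section{Building the algebra and the ultrafilter}\label{s:build}

\begin{defn}
Let $\ba$ be filtered and let $\uu$ be an ultrafilter on $\ba$. A \emph{diagram} for $T$ on a set $A$ of constants is a homomorphism $\psi\mapsto\|\psi\|$ into $\ba$ from the algebra of sentences with constants from $A$, modulo $T$. It can be viewed as a $\ba$-name for the complete type of $A$. It is \emph{filtered} if $A$ is an increasing union $\bigcup_{\alpha<\delta}A_\alpha$, where sentences over $A_\alpha$ have values in $\ba^\alpha$.

A \emph{problem} consists of a low $T$ with (W), a filtered diagram on a set $A$ of size at most $\lambda$, and a complete type $p(x)$ over $A$ in the theory $\{\psi:\|\psi\|\in\uu\}$. A \emph{solution} is a family $\mathbf x_\psi\in\uu$, for $\psi\in p$, with $\bigwedge_{\psi\in u}\mathbf x_\psi\le\|\exists x\bigwedge u\|$ for all finite $u\subseteq p$.
\end{defn}

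\begin{obs}\label{small}
A diagram on a set of size at most $\kappa$ is filtered.
\end{obs}

\begin{proof}
List the set as $\{a_i:i<\kappa\}$. Since $\delta$ has cofinality $\kappa$, there is an increasing $f:\kappa\to\delta$ such that sentences over $\{a_{i'}:i'\le i\}$ have values in $\ba^{f(i)}$. Put $A_\alpha=\{a_i:f(i)\le\alpha\}$.
\end{proof}

For a complete subalgebra $\mathfrak A$ of a complete algebra, let $\pi_{\mathfrak A}(\mathbf b)$ be the least element of $\mathfrak A$ above $\mathbf b$. This map preserves joins. Suppose $\ba$ is a complete subalgebra of $\ba'$ and both are filtered. A \emph{lifting} of a fan $(\ca,h_\eta)$ for $\ba$ is a fan $(\ca',h'_\eta)$ for $\ba'$ such that $\ca$ is a complete subalgebra of $\ca'$, each $h'_\eta$ extends $h_\eta$, and
\begin{equation}\label{e:lift}
\pi_{\ca}\big(h'_\eta(\mathbf b)\big)=h_\eta\big(\pi_\ba(\mathbf b)\big)\quad\text{for all }\mathbf b\in\ba'.
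\end{equation}
A lifting of a lifting is a lifting. If every fan has a lifting, then large elements of $\ba$ remain large in $\ba'$.

\begin{lemma}\label{step}
Let $\ba$ be filtered, of size at most $2^\lambda$, and let $\uu$ be an ultrafilter of large elements. Given a problem, there are a filtered $\ba'$ of size at most $2^\lambda$, with $\ba$ a complete subalgebra and $\ba^\alpha\subseteq(\ba')^\alpha$, and an ultrafilter $\uu'\supseteq\uu$ of large elements of $\ba'$, such that the problem has a solution in $\uu'$. Moreover, every fan for $\ba$ has a lifting to $\ba'$.
\end{lemma}

\begin{proof}
\emph{Step 1: the algebra.} We first extend the diagram to a filtered diagram on a set $X=\bigcup_{\alpha<\delta}X_\alpha$ of size at most $2^\lambda$, with $A_\alpha\subseteq X_\alpha$. At stage $\alpha$, work in $V^{\ba^\alpha}$. Amalgamate the diagrams of $\bigcup_{\beta<\alpha}X_\beta$ and $A_\alpha$ over their common part $\bigcup_{\beta<\alpha}A_\beta$. Then add $2^\lambda$ new constants, realizing all finitary types over countable subsets of the amalgam. There are at most $(2^\lambda)^{\aleph_0}=2^\lambda$ such types, by the ccc.

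In $V^\ba$, each countable subset of $X$ is covered by a countable set from $V$. A type over the latter set lies in some $V^{\ba^\alpha}$. So in $V^\ba$, the set $X$ realizes every finitary type over a countable subset of itself.

Choose a countable $D\subseteq A$ over which $p$ does not fork, and $\gamma<\delta$ with $D\subseteq X_\gamma$. Let $\ba'$ be the completion of $\ba*\dot Q(X,D)$. It is ccc by \ref{poset}(a), and has size at most $2^\lambda$. For a formula $\psi(x)$ over $X$, let $\mathbf x_\psi$ be the Boolean value of ``$\psi$ belongs to the generic type''. The elements $\mathbf b\wedge\mathbf x_\psi$, for $\mathbf b\in\ba$, are dense in $\ba'$, and
\[ \mathbf x_\psi\wedge\mathbf x_{\psi'}=\mathbf x_{\psi\wedge\psi'},\qquad \pi_\ba(\mathbf x_\psi)=\|\psi\text{ does not fork over }D\|\le\|\exists x\,\psi\|. \]
For $\alpha<\gamma$, put $(\ba')^\alpha=\ba^\alpha$. For $\alpha\ge\gamma$, let $(\ba')^\alpha$ be completely generated by $\ba^\alpha$ and the $\mathbf x_\psi$ with $\psi$ over $X_\alpha$. The union of this chain is complete and contains a generating set, so $\ba'$ is filtered.

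\smallskip
\emph{Step 2: lifting fans.} Let $(\ca,h_\eta)$ be a fan on $F$ at $\bar\alpha$, and put $X_\delta=X$. An \emph{amalgam} of the fan consists of $\ca$-names for a model $N\models T$ and maps $f_\eta:X\to N$ such that:
\begin{itemize}
\item $\|N\models\psi(f_\eta(\bar e))\|=h_\eta\|\psi(\bar e)\|$ for all $\psi$ and all $\bar e$ from $X$;
\item $f_\eta$ and $f_{\eta'}$ agree on $X_{\alpha_i}$ whenever $\eta\approx_i\eta'$.
\end{itemize}
Amalgams exist. Add the points of $F$ one at a time, and amalgamate the new copy of $X$ over $X_{\alpha_i}$ with an earlier copy for which $\eta\approx_i\eta'$ with $i$ maximal, or over the empty set if there is none. This is possible by (F1), and suffices because the relations $\approx_i$ are nested.

Fix any amalgam. Let $j\le k$ be least with $\alpha_j\ge\gamma$. For each $\approx_j$-class $K$ of $F$, the maps $f_\eta$ with $\eta\in K$ agree on $D$; call the image $D_K$. Let $\ca'$ be the completion of $\ca*\prod_K\dot Q(N,D_K)$. It adds a generic filter $H\subseteq\ca$ and types $q_K$ over $N$.

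For $\eta\in K$, the filter $G_\eta=h_\eta^{-1}[H]$ is generic on $\ba$. Apply \ref{poset}(b) with $W=V[G_\eta]$ and $W'=V[H]$. It shows that $\{\psi:f_\eta(\psi)\in q_K\}$ is $Q(X,D)$-generic over $V[G_\eta]$. So $h_\eta$ extends to a complete homomorphism $h'_\eta:\ba'\to\ca'$ with
\[ h'_\eta(\mathbf x_\psi)=\|f_\eta(\psi)\in q_K\|. \]
Forking depends only on the type of the parameters over the base. Hence \eqref{e:lift} holds for the elements $\mathbf b\wedge\mathbf x_\psi$, and so for all elements. Condition (F1) is inherited when $i<j$, since then $(\ba')^{\alpha_i}=\ba^{\alpha_i}$. When $i\ge j$, two $\approx_i$-equivalent points use the same $q_K$ and the same copy of $X_{\alpha_i}$, so their homomorphisms agree on the generators of $(\ba')^{\alpha_i}$. The labels are unchanged. Thus we have a lifting.

\smallskip
\emph{Step 3: the ultrafilter.} By \ref{ideal}(b), it remains to show that $\mathbf b\wedge\mathbf x_{\theta(x,a)}$ is large whenever $\mathbf b\in\uu$ and $\theta(x,a)\in p$. By \ref{open} there are $d$ from $D$ and $\chi$ certifying $\theta$ with $\|\chi(a,d)\|\in\uu$. Shrinking $\mathbf b$, we may assume $\mathbf b\le\|\chi(a,d)\|$.

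Fix $\bar\alpha$, let $j$ be as in Step 2, and let $(Z,m)$ witness that $\mathbf b$ is large at $\bar\alpha$ in $\ba$. For each finite $F$, choose a fan $(\ca_F,h_\eta)$ in $\mathbf b$, an amalgam of it, and an ultrafilter $\mathcal W_F$ on $\ca_F$. The formulas about $(f_\eta(a),f_\eta(d))_{\eta\in F}$ whose values lie in $\mathcal W_F$ form a complete type in $V$. Realize it by $(a^F(\eta),d^F(\eta))_{\eta\in F}$. This is a local system to which Lemma \ref{key} applies. Let $(Z',m')$ be the resulting refinement.

Let $F_0\subseteq[Z']\times E$ be finite, and take $F_1\subseteq F$ as in that lemma. By \ref{open}, the nonforking in its conclusion is guaranteed by a formula. The value of this formula lies in $\mathcal W_F$, so it is nonzero. Relativize the fan and its amalgam to this value, restrict them to $F_1$, and transport them to $F_0$. We obtain a fan in $\mathbf b$ on $F_0$ for the shape $(Z',m')$, with an amalgam in which, for every $\approx'_j$-class $K$, the formula
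\[ \bigwedge_{\eta\in K}\theta(x,f_\eta(a)) \]
is forced not to fork over the image of $d$, and hence over $D_K$. These formulas form a condition in $\prod_K\dot Q(N,D_K)$. Lift the fan by Step 2 and relativize to this condition. The result lies in $\mathbf b\wedge\mathbf x_{\theta(x,a)}$.
\end{proof}

\begin{claim}\label{iterate}
There are a filtered algebra $\ba$ of size at most $2^\lambda$ and an ultrafilter $\uu$ of large elements of $\ba$, containing every $\mathbf b_u$, such that every problem has a solution.
\end{claim}

\begin{proof}
We build a finite support iteration $\langle\ba_\xi:\xi\le2^\lambda\rangle$, with an increasing chain of ultrafilters $\uu_\xi$ of large elements. We require that for $\epsilon<\xi$, every fan for $\ba_\epsilon$ has a lifting to $\ba_\xi$. Claims \ref{start} and \ref{ideal} give $\uu_0$. At successor stages, apply \ref{step} to one problem.

At a limit $\xi$, let $\ba_\xi$ be the completion of $\bigcup_{\epsilon<\xi}\ba_\epsilon$. It is ccc and has size at most $2^\lambda$. Let $\ba^\alpha_\xi$ be completely generated by $\bigcup_{\epsilon<\xi}\ba^\alpha_\epsilon$. To lift a fan, build a chain of liftings $(\ca_\epsilon,h^\epsilon_\eta)$, using Step 2 above at successors and the following argument at limits.

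Let $\ca_\xi$ be the completion of $\bigcup_{\epsilon<\xi}\ca_\epsilon$, and let $h_\eta=\bigcup_{\epsilon<\xi}h^\epsilon_\eta$. Suppose $\mathcal A$ is predense in $\bigcup_{\epsilon<\xi}\ba_\epsilon$ and $0<\mathbf e\in\ca_\epsilon$. The elements $\pi_{\ba_\epsilon}(\mathbf a)$, for $\mathbf a\in\mathcal A$, have join $1$. So for some $\mathbf a\in\mathcal A$, the element $\mathbf e$ meets $h^\epsilon_\eta(\pi_{\ba_\epsilon}\mathbf a)$, which equals $\pi_{\ca_\epsilon}(h_\eta\mathbf a)$ by \eqref{e:lift}. Hence $\mathbf e$ meets $h_\eta(\mathbf a)$. Thus $h_\eta$ preserves predense sets, and extends to a complete homomorphism on $\ba_\xi$. Conditions (F1) and \eqref{e:lift} pass to the completions.

It follows that $\bigcup_{\epsilon<\xi}\uu_\epsilon$ generates a filter of large elements. Extend it to $\uu_\xi$ by \ref{ideal}(b).

Finally, $2^\lambda$ has cofinality greater than $\lambda$, and the algebras are ccc. So every problem for the last pair $(\ba,\uu)$ is already a problem at some earlier stage. There are at most $2^\lambda$ problems at each stage, up to renaming, and the usual bookkeeping treats them all.
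\end{proof}

\section{The separation theorem for ultrapowers}\label{s:sep}

We return to $\lambda$ by the existence theorem of Malliaris and Shelah.

\begin{fact}[\cite{MS999}]\label{exist}
Let $\ba$ be a complete Boolean algebra of size at most $2^\lambda$ with the $\lambda^+$-chain condition. There is a surjective homomorphism $\jj:\mathcal P(\lambda)\to\ba$ such that $\de_0=\jj^{-1}(1)$ is a regular filter and is $\lambda^+$-good. That is, every monotonic $f:[\lambda]^{<\aleph_0}\to\de_0$ has a multiplicative refinement with values in $\de_0$.
\end{fact}

\begin{theorem}[Separation Theorem for ultrapowers]\label{main}
Fix a frame and cardinals $\lambda\ge\kappa$, with $\kappa$ regular and uncountable. There is a regular ultrafilter $\de$ on $\lambda$ such that:
\begin{enumerate}
\item[(a)] if $\lambda=\kappa$, then $\de$ is good for every low theory with \textup{(W)};
\item[(b)] for any $\lambda$, $\de$ is good for the random graph $\trg$, and for $\Sp_q$, whenever the theory in question has \textup{(W)};
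\item[(c)] if $T$ has \textup{(S)} and $M\models T$, then $M^\lambda/\de$ is not $\kappa^+$-saturated.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\ba,\uu$ from \ref{iterate} and $\jj$ from \ref{exist}. Let $\de=\jj^{-1}[\uu]$. It is regular because it contains $\de_0$.

(a) Let $p(x)$ be a complete type over a set $A$ of size at most $\lambda$ in $M^\lambda/\de$. Choosing representatives gives a diagram $\|\psi\|=\jj\{t:M\models\psi[t]\}$ on $A$. It is filtered by \ref{small}, so $p$ has a solution $(\mathbf x_\psi)$. Choose sets $Y_\psi$ with $\jj(Y_\psi)=\mathbf x_\psi$. For finite $u\subseteq p$, let $f(u)$ be the set of $t$ such that, for all $v\subseteq u$,
\[ t\in\bigcap_{\psi\in v}Y_\psi\ \Longrightarrow\ M\models\Big(\exists x\bigwedge v\Big)[t]. \]
Then $f$ is monotonic with values in $\de_0$. Let $f'$ be a multiplicative refinement in $\de_0$, and let $(R_\psi)$ be a regularizing family in $\de_0$. The sets $Y_\psi\cap f'(\{\psi\})\cap R_\psi$ belong to $\de$. Each index $t$ lies in finitely many of them, and the corresponding formulas have a common solution at $t$. These solutions define a realization of $p$.

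(b) Both theories are low (see \S\ref{s:cons}). We may assume $p$ is nonalgebraic. By quantifier elimination, $p$ is then generated by a set $p_0$ of formulas which specify the edges, or the values of the form, between $x$ and $A$, and which say that $x$ is outside $A$, or its span. For finite $u\subseteq p_0$, the value $\|\exists x\bigwedge u\|$ depends only on the equalities, or the linear relations, among the parameters.

In $V$, fix a set of $\lambda$ vertices without edges, or a totally isotropic subspace of dimension $\lambda$. In $V^\ba$, choose elements $\dot r_a$ of it, for $a\in A$, satisfying exactly the equalities, or linear relations, given by the diagram of $A$. By the ccc, each $\dot r_a$ is decided by an antichain in some $\ba^\alpha$. So the diagram of the $\dot r_a$ is filtered, and it gives the same values $\|\exists x\bigwedge u\|$. A solution for a completion of $p_0$ in this diagram supplies the elements $\mathbf x_\psi$ for $\psi\in p_0$. Conclude as in (a).

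(c) Let $S\subseteq\delta$ be cofinal of size $\kappa$, with $T^\alpha=T$ on $S$. We may assume $M$ is the chosen countable model; write $\vp$ for the chosen formula. For $\alpha\in S$, lift the countable maximal antichain $(\|\dot c_\alpha=c\|)_c$ to disjoint subsets of $\lambda$. The remainder has image $0$ under $\jj$, and we add it to one piece. This gives a function $c_\alpha$ on $\lambda$ with $\jj\{t:c_\alpha(t)=c\}=\|\dot c_\alpha=c\|$ for every $c$.

For finite $u\subseteq S$, the image under $\jj$ of $\{t:M\models\exists\bar x\bigwedge_{\alpha\in u}\vp(\bar x,c_\alpha(t))\}$ is at least $\mathbf b_u$. Likewise the image of its complement is at least $\neg\mathbf b_u$. So the image is exactly $\mathbf b_u$, and $\{\vp(\bar x,c_\alpha/\de):\alpha\in S\}$ is a partial type. If $\bar e/\de$ realized it, the elements $\mathbf y_\alpha=\jj\{t:M\models\vp(\bar e(t),c_\alpha(t))\}$ of $\uu$ would contradict \ref{omit}.
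\end{proof}

Together with \ref{translate}, the case $\lambda=\kappa$ gives the theorem of the introduction. In particular:

\begin{concl}\label{main-c}
Let $\xc$ be a countable context. Suppose $T_0$ is low and $\xc$-superstable and $T_1$ is not $\xc$-stable. Then $\neg(T_1\tlf_\kappa T_0)$ for every regular uncountable $\kappa$, and so $\neg(T_1\tlf T_0)$.
\end{concl}

\begin{disc}\label{sharp}
Both departures from the hypotheses of \cite{MS1149} are necessary.

First, let $T_1$ be a strictly stable theory without the finite cover property. It is $\xc$-unsuperstable for every countable $\xc$ by \cite[6.7]{MS1149}. Yet every regular ultrafilter is good for it \cite[VI.5]{Shc}. So ``not $\xc$-stable'' cannot be weakened to ``$\xc$-unsuperstable''.

Second, let $T_0$ be the supersimple nonlow theory of Casanovas and Kim \cite{CK}. It is $\xc$-superstable for some countable $\xc$ by \cite[9.8]{MS1149}. Let $T_1$ be the nonlow theory of Casanovas \cite{Ca}, in which each element of one sort has exactly $n$ neighbours in the $n$th of a sequence of infinite sets. Here a single formula has a consistent infinite sequence of instances, each dividing over the earlier parameters. So $T_1$ is not $\xc$-stable, again by \cite[6.7]{MS1149}. But $T_1$ is $\tlf$-below every nonlow theory \cite{Ulow}, so $T_1\tlf T_0$. Thus ``low'' cannot be removed.
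\end{disc}

If we ask only for a $\kappa$-saturated model, the two degrees of saturation can be arbitrarily far apart for every low theory.

\begin{theorem}\label{gap}
Let $T_0$ be low with \textup{(W)} and let $T_1$ have \textup{(S)}. Let $T_*$ be a theory, of any size, having both as reducts. For every regular uncountable $\kappa$ and every $\mu$, there is a $\kappa$-saturated model of $T_*$ whose $T_0$-reduct is $\mu$-saturated and whose $T_1$-reduct is not $\kappa^+$-saturated.
\end{theorem}

\begin{proof}
We may assume $T_*$ has Skolem functions. Put $\delta=\kappa$ and $T^\alpha=T_1$, with formula $\vp$. We add constants, each having a \emph{level} below $\kappa$. We begin with tuples $\dot c_\alpha$ of level $\alpha+1$.

A fan is now a family $(f_\eta)_{\eta\in F}$ of interpretations of the constants in the monster model of $T_*$. We require that $f_\eta$ and $f_{\eta'}$ agree on constants of level at most $\alpha_i$ when $\eta\approx_i\eta'$, and that the labels $f_\eta(\dot c_{\alpha_i})$ satisfy (F3). It lies in a sentence if every $f_\eta$ satisfies that sentence. Define large sentences as before. The proofs of \ref{ideal} and \ref{start} apply, with no need to relativize or to move the labels into a countable model. Adding constants preserves largeness. So there is a complete theory $\Gamma$ of large sentences containing every $\exists\bar x\bigwedge_{\alpha\in u}\vp(\bar x,\dot c_\alpha)$. We can enlarge such a $\Gamma$ in two ways, completing it by \ref{ideal}(b) each time.

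First, let $r(x)$ be a type over fewer than $\kappa$ closed terms. Add a constant $e$ whose level exceeds those of all constants in $r$. For $\zeta\in\Gamma$ and $\psi\in r$, a fan in $\zeta\wedge\exists x\,\psi$ becomes a fan in $\zeta\wedge\psi(e)$ when $e$ is interpreted by the Skolem function for $\psi$.

Second, let $p(x)$ be a complete $T_0$-type over any set of closed terms. It does not fork over a countable set $D$. Add a constant $e$ of a level $\gamma$ above those of all constants in $D$. Given $\zeta\in\Gamma$ and $\theta(x,a)\in p$, choose $\chi$ and $d$ by \ref{open}. Given $\bar\alpha$, let $j$ be least with $\alpha_j\ge\gamma$. Fans in $\zeta\wedge\chi(a,d)$ give a local system $(f_\eta(a),f_\eta(d))$. By \ref{key} we may refine the shape so that each finite set carries a fan in $\zeta$ for which $\bigwedge_{\eta\in K}\theta(x,f_\eta(a))$ is consistent on every $\approx'_j$-class $K$. Interpret $e$ on $K$ by a solution. So $\zeta\wedge\theta(e,a)$ is large.

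Iterate these steps, taking unions at limits, until the model of closed terms has the two required saturation properties. Suppose a tuple $\bar t$ of closed terms realized $\{\vp(\bar x,\dot c_\alpha):\alpha<\kappa\}$. Choose $\alpha$ above the levels of its constants. Then $\vp(\bar t,\dot c_\alpha)$ is large at $(\alpha)$. On the fan used in \ref{omit}, $\bar t$ has a single value, and this contradicts (F3).
\end{proof}

\section{Consequences for Keisler's order}\label{s:cons}

The theory $\Sp_q$, for $q$ prime, is $\aleph_0$-categorical, unstable and supersimple. The type of a tuple is determined by its linear relations and the values of the form $\beta$; see \cite{CH}. Like $\trg$, it is low, because all simple $\aleph_0$-categorical theories are \cite{CW}.

Fix a prime $p$, and order $\F_p$ by $0<1<\dots<p-1$. A basis $e_1,\dots,e_d$ of a finite $\F_p$-space induces a \emph{natural order}, in which two vectors are compared at the largest index where their coefficients differ. We call it a \emph{natural basis} for that order. The naturally ordered spaces form a Fra\"iss\'e class. By the Graham-Leeb-Rothschild theorem, the automorphism group of its limit $V_p$ is extremely amenable \cite[\S6]{KPT}. Let $Y\subseteq V_p$ be the set of vectors which are least among the nonzero vectors of their line. In any natural basis, these are the vectors with leading coefficient $1$. They all have the same type.

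Let $J$ be the disjoint union of $\omega$ named copies of $V_p$. Let $I_n$ consist of one fixed element of $Y$ in each of the first $n$ copies. Then $E=Y^\omega$, and (H) is clear. The group $\operatorname{Aut}(V_p)^\omega$ is extremely amenable, being a product of such groups. It acts continuously on the compact space of types of families of arrays with given supports. A fixed point in the closure of an orbit is the type of an indiscernible family based on the given one. So (M) holds, and we have a frame, which we call $\mathbf f_p$.

\begin{claim}\label{collapse}
Let $w_1,\dots,w_r$ be functions from $Y$ to a vector space over a field of characteristic different from $p$. Suppose the linear relations among their values are preserved by partial isomorphisms of $V_p$. If $\sum_l w_l(y_l)=0$, then $\sum_l w_l(y)=0$ for every $y\in Y$.
\end{claim}

\begin{proof}
Let $U$ be a finite subspace containing the $y_l$, with natural basis $e_1,\dots,e_d$. Collecting terms, write the relation as $\sum_{v\in Y\cap U}w^v(v)=0$, where $w^v$ is the sum of the $w_l$ with $y_l=v$.

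Choose $u\in V_p$ so that $u,e_1,\dots,e_d$ is a natural basis of its span. For each linear $\phi:U\to\F_p$, the map $v\mapsto v+\phi(v)u$ is linear and preserves the order. Hence
\[ \sum_{v\in Y\cap U}w^v\big(v+\phi(v)u\big)=0. \]
Fix $v_0\in Y\cap U$ and $c\in\F_p$, and sum this over all $\phi$ with $\phi(v_0)=c$. Any other $v\in Y\cap U$ is linearly independent from $v_0$. So $\phi(v)$ is equidistributed, and the contribution of $v$ does not depend on $c$. Therefore $p^{d-1}w^{v_0}(v_0+cu)$ does not depend on $c$. As $p$ is invertible, neither does $w^{v_0}(v_0+cu)$.

Now let $y\ne y'$ in $Y\cap U$ have the same leading index. Let $u'\in Y$ span the line of $y-y'$. Subtract a multiple of $u'$ from $y$ to get a vector $v'$ with coefficient $0$ at the leading index of $u'$. Then $(u',v')$ is a natural basis of its span, as is $(u,v_0)$, and $y,y'\in v'+\F_pu'$. So $w^{v_0}(y)=w^{v_0}(y')$.

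Thus the relation can be rewritten as $\sum_i\tilde w_i(e_i)=0$, where $\tilde w_i$ is the sum of the $w^v$ over those $v$ with leading index $i$. Insert a new natural basis vector $e'$ just after $e_i$. Replacing $e_i$ by $e'$ preserves the relation, so $\tilde w_i(e_i)=\tilde w_i(e')$. For $i>1$, the pairs $(e_i,e')$ and $(e_1,e_i)$ have the same type, so $\tilde w_i(e_i)=\tilde w_i(e_1)$. Hence $\sum_l w_l(e_1)=\sum_i\tilde w_i(e_1)=0$. Every $y\in Y$ has the type of $e_1$.
\end{proof}

\begin{claim}\label{spW}
If $q\ne p$, then $\Sp_q$ has \textup{(W)} in $\mathbf f_p$.
\end{claim}

\begin{proof}
Let $\{a_i\}$ be an indiscernible set of arrays, and let $c$ realize $\{\theta(x,a_i(\id)):i<\omega\}$. Suppose first that $c$ is a linear combination of entries of the $a_i(\id)$. If the finitely many arrays involved are supported on $I_m$, then by indiscernibility $c$ satisfies $\theta(x,a_i(g))$ for all $i$ and all $g\sim_m\id$.

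Otherwise, consider any linear relation among entries of tuples $a_i(g)$. By \ref{collapse}, it remains true when the $n$th coordinate of every $g$ in it is replaced by that of $\id$. Only finitely many coordinates matter, so we can replace them all. Hence there is a linear map $\rho$, on the span of all entries of all the $a_i(g)$, with $\rho(a_i(g))=a_i(\id)$. Choose $c'$ outside this span with $\beta(c',v)=\beta(c,\rho(v))$ for all $v$ in it. Then $c'a_i(g)\equiv ca_i(\id)$ for all $i$ and $g$, so $m=0$ works.
\end{proof}

\begin{claim}\label{spS}
The following have \textup{(S)} in $\mathbf f_p$: the theory $\Sp_p$, the theory of any pseudofinite field of characteristic $p$, and any completion of \textup{ACFA} of characteristic $p$.
\end{claim}

\begin{proof}
For $\Sp_p$, choose injective linear maps $\iota_n:V_p\to\mon$ with linearly independent images. Let $c_n(g)=\iota_n(g_n)$, and let $\vp(x,y)$ be $\beta(x,y)=1$. For each $g$ the vectors $c_n(g)$ are independent, which gives consistency. Let $(u,v)$ be a natural basis of a plane in $V_p$. Let $\bar g^n$ consist of the three sequences which agree with $\id$ except at coordinate $n$, where they are $u$, $v$, $u+v$. No linear functional takes the value $1$ on two vectors and on their sum.

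Now let $F$ be a saturated pseudofinite field of characteristic $p$, and let $\wp(z)=z^p-z$. In a finite field of characteristic $p$, the image of $\wp$ is the kernel of the trace, and the trace form is nondegenerate. By Ax \cite{Ax}, two consequences transfer to $F$. First, there is $\varepsilon\in F\setminus\wp(F)$. Second, for any finitely many $\F_p$-independent $y_n$, some $x$ has $xy_n-\varepsilon\in\wp(F)$ for all $n$. So the argument above works with $\iota_n:V_p\to F$, the arrays $(\iota_n(g_n),\varepsilon)$, and the formula $xy-y'\in\wp(F)$. For ACFA, apply this in the fixed field, which is pseudofinite \cite{ChH}.
\end{proof}

\begin{theorem}\label{antichain}
For every prime $p$ and every uncountable $\lambda$, there is a regular ultrafilter $\de$ on $\lambda$ with the following properties. It is good for $\trg$ and for $\Sp_q$ for all primes $q\ne p$. If $M$ is a model of $\Sp_p$, or is a pseudofinite field or a model of \textup{ACFA} of characteristic $p$, then $M^\lambda/\de$ is not $\aleph_2$-saturated.
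\end{theorem}

\begin{proof}
Apply \ref{main}(b),(c) to $\mathbf f_p$ with $\kappa=\aleph_1$, using \ref{spW} and \ref{spS}. The ultrafilter is good for $\trg$ because $\trg$ is $\tlf$-minimum among the unstable theories \cite{Ma}.
\end{proof}

\begin{concl}
The theories $\Sp_p$, for $p$ prime, are pairwise incomparable in $\tlf_\lambda$ for every uncountable $\lambda$. In particular, Keisler's order has an infinite antichain of $\aleph_0$-categorical supersimple theories.
\end{concl}

\begin{concl}
In positive characteristic, every completion of \textup{ACFA}, and the theory of every pseudofinite field, lies strictly above the random graph in Keisler's order.
\end{concl}

Here we use again that these theories are unstable, and so lie above $\trg$.

\section{Further remarks and open questions}\label{s:q}

The restriction $\lambda=\kappa$ in \ref{main}(a) is used only in \ref{small}. A diagram on more than $\kappa$ constants need not be filtered, and we could get around this only in the cases of \ref{main}(b).

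\begin{qst}
Does \ref{main}\textup{(a)} hold for all $\lambda\ge\kappa$?
\end{qst}

Theorem \ref{main} does not decide the low theories which are $\xc$-stable but fail (W).

\begin{qst}
For a countable context $\xc$, is the class of low $\xc$-stable theories closed downwards in Keisler's order?
\end{qst}

The proof of \ref{spS} depends on Artin-Schreier extensions, and we have not determined which pseudofinite fields have (W) in $\mathbf f_p$.

\begin{qst}
Are pseudofinite fields of distinct positive characteristics incomparable in Keisler's order? Are those of characteristic zero equivalent to the random graph?
\end{qst}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968).

\bibitem{BS} A. Blass and S. Shelah, \emph{Ultrafilters with small generating sets}, Israel J. Math. 65 (1989).

\bibitem{Bu} S. Buechler, \emph{Lascar strong types in some simple theories}, J. Symbolic Logic 64 (1999).

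\bibitem{Ca} E. Casanovas, \emph{The number of types in simple theories}, Ann. Pure Appl. Logic 98 (1999).

\bibitem{CK} E. Casanovas and B. Kim, \emph{A supersimple nonlow theory}, Notre Dame J. Formal Logic 39 (1998).

\bibitem{CW} E. Casanovas and F. Wagner, \emph{Local supersimplicity and related concepts}, J. Symbolic Logic 67 (2002).

\bibitem{ChH} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{CH} G. Cherlin and E. Hrushovski, \emph{Finite structures with few types}, Princeton University Press, 2003.

\bibitem{JS} J. Ihoda (H. Judah) and S. Shelah, \emph{Souslin forcing}, J. Symbolic Logic 53 (1988).

\bibitem{KPT} A. Kechris, V. Pestov and S. Todor\v{c}evi\'c, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. 15 (2005).

\bibitem{Ke} H. J. Keisler, \emph{Ultraproducts which are not saturated}, J. Symbolic Logic 32 (1967).

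\bibitem{Kim} B. Kim, \emph{Simplicity theory}, Oxford University Press, 2014.

\bibitem{Ma} M. Malliaris, \emph{Hypergraph sequences as a tool for saturation of ultrapowers}, J. Symbolic Logic 77 (2012).

\bibitem{MS999} M. Malliaris and S. Shelah, \emph{A dividing line within simple unstable theories}, Adv. Math. 249 (2013).

\bibitem{MS1050} M. Malliaris and S. Shelah, \emph{Keisler's order has infinitely many classes}, arXiv:1503.08341.

\bibitem{MS1149} M. Malliaris and S. Shelah, \emph{A separation theorem for simple theories}, arXiv:1810.09604.

\bibitem{MS1167} M. Malliaris and S. Shelah, \emph{Keisler's order is not simple (and simple theories may not be either)}, arXiv:1906.10241.

\bibitem{MS1218} M. Malliaris and S. Shelah, \emph{Some simple theories from a Boolean algebra point of view}, arXiv:2108.05314.

\bibitem{MS1221} M. Malliaris and S. Shelah, \emph{Shearing in some simple rank one theories}, arXiv:2109.12642.

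\bibitem{Sh93} S. Shelah, \emph{Simple unstable theories}, Ann. Math. Logic 19 (1980).

\bibitem{Shc} S. Shelah, \emph{Classification theory}, second edition, North-Holland, 1990.

\bibitem{Ulow} D. Ulrich, \emph{Low is a dividing line in Keisler's order}, arXiv:1704.01537.

\bibitem{Upseudo} D. Ulrich, \emph{Pseudosaturation and the interpretability orders}, arXiv:1811.05448.

\bibitem{Uamal} D. Ulrich, \emph{Amalgamation and Keisler's order}, arXiv:1811.09902.

\end{thebibliography}

\end{document}
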